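\documentclass[letterpaper]{article}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{introT}{Theorem \ref{th:main}}
\newtheorem*{introF}{Theorem \ref{th:fbf}}
\newtheorem*{introI}{Theorem \ref{th:faithful}}
\newtheorem*{introC}{Theorem \ref{th:criterion}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\define}[1]{\textbf{#1}}
\newcommand{\free}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}

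\begin{document}

\title{\textbf{\Large Relative property (T) and the geometry of free group extensions}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\free$ be a free group of finite rank at least $4$. We prove that $\free$ has relative property (T) in every extension whose monodromy group has finite index in $\Out(\free)$, with no assumption on the quotient. Taking the quotient to be free, we obtain what appear to be the first free-by-free groups without the Haagerup property. One of them has the form $F_4\rtimes F_2$, and in rank at least $6$ there are examples with injective monodromy. The proof rests on a criterion for relative property (T) that extends a theorem of Ioana and Cornulier--Tessera from abelian to arbitrary normal subgroups. Our examples are not hyperbolic, and we do not decide whether every hyperbolic free-by-free group is cubulable.
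\end{abstract}

\section{Introduction}

Fix a free group $\free$ of finite rank $r$. An extension of countable groups
\begin{equation}\label{ses}
1\longrightarrow \free\longrightarrow E\longrightarrow Q\longrightarrow 1
\end{equation}
determines a homomorphism $Q\to\Out(\free)$, whose image $\Gamma$ we call the \define{monodromy group}. Conjugation maps $E$ onto the preimage $E_\Gamma$ of $\Gamma$ in $\Aut(\free)$. Dowdall and Taylor \cite{DT1,DT2} showed how the coarse geometry of $E_\Gamma$ is governed by $\Gamma$. In particular, $E_\Gamma$ is hyperbolic whenever $\Gamma$ is finitely generated and quasi-isometrically embeds into their co-surface graph.

This paper concerns a different aspect of the geometry of \eqref{ses}, namely its actions on cube complexes and Hilbert spaces. When $Q=\Z$ there are many such actions. The group $E$ then has the Haagerup property \cite{CCJJV}, meaning that it acts metrically properly by isometries on a Hilbert space, and if $E$ is hyperbolic it is even cocompactly cubulated by Hagen--Wise \cite{HW}. Much less is known when $Q$ is a nonabelian free group, in which case $E$ is called \define{free-by-free}. Gautero \cite{Gau} proved the Haagerup property for the nonlinear free-by-free group of Formanek and Procesi. To our knowledge, the general case has remained open.

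\begin{question}[cf.\ \cite{Gau}]\label{q:haagerup}
Does every free-by-free group have the Haagerup property?
\end{question}

The answer is no. Our main result is an analogue for free kernels of the theorem of Kazhdan and Margulis that $\Z^2$ has relative property (T) in $\Z^2\rtimes\SL_2(\Z)$.

\begin{introT}[Relative property (T)]
Suppose that $r\ge4$ and that the monodromy group of \eqref{ses} has finite index in $\Out(\free)$. Then the pair $(E,\free)$ has relative property (T).
\end{introT}

The point is that $Q$ is arbitrary. For $E=\Aut(\free)$, the statement is immediate from property (T) for $\Aut(\free)$, proved by Kaluba--Nowak--Ozawa \cite{KNO}, Kaluba--Kielak--Nowak \cite{KKN} and Nitsche \cite{Nit}, and we use their result. In general, however, $\Aut(\free)$ is at best a quotient of $E$. A unitary representation of $E$ need not factor through this quotient, and $E$ need not contain any infinite Kazhdan group.

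\begin{introF}[Free-by-free groups]
For each $r\ge4$ there is a semidirect product $E=\free\rtimes F_2$ such that $(E,\free)$ has relative property (T). The group $E$ is residually finite and locally indicable, and it has a finite $2$--dimensional classifying space. It does not have the Haagerup property, and $\free$ has bounded orbits in every action of $E$ on a $\mathrm{CAT}(0)$ cube complex of any dimension.
\end{introF}

In these examples a large subgroup of $F_2$ acts trivially. The failure of the Haagerup property also occurs among the groups $E_\Gamma$ themselves.

\begin{introI}[Injective monodromy]
For each $r\ge6$ there is an undistorted free subgroup $\Gamma\le\Out(\free)$ of rank $2$ such that $E_\Gamma$ does not have the Haagerup property.
\end{introI}

The proof has two steps. The first replaces a representation of $E$ by a state on the full group $C^*$--algebra $C^*(\free)$. The action of $E$ on states does factor through $E_\Gamma$, and it can be implemented unitarily. This leads to the following criterion, in which a \define{deformation} is a sequence of states that converges to the trivial character, contains no part of it, and is asymptotically invariant in norm (Definition~\ref{def:deformation}).

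\begin{introC}[Criterion]
Let $N$ be a normal subgroup of a countable group $E$, and let $G$ be the image of $E$ in $\Aut(N)$. If $N$ has no $G$--deformation, then $(E,N)$ has relative property (T). The converse holds when $E=N\rtimes Q$.
\end{introC}

The second step rules out deformations of $\free$. Property (T) for $E_\Gamma$ moves an almost invariant state to an invariant one, and an invariant state is a trace because $E_\Gamma$ contains the inner automorphisms. Nielsen automorphisms then force this trace to be nearly trivial on two free factors of corank $1$. For a general state this would say nothing about the group they generate, but for a trace it does.

Several ingredients come from earlier work. When $N$ is abelian, states are probability measures on the dual group, and Theorem~\ref{th:criterion} is due to Ioana \cite{Ioa} and Cornulier--Tessera \cite{CT}, following Burger \cite{Bur} and Shalom \cite{Sha}. We replace the square root of a measure by the corresponding vector in Haagerup's standard form \cite{Haa}, a familiar device in operator algebras. The observation that each element of a proper free factor is a product of two primitive elements is classical. Homomorphisms to $\Z$ that are nonzero on the kernel of a free-by-free group, the simplest obstruction to relative property (T), were studied by Kropholler and Walsh \cite{KW}.

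One would most like to know whether a \emph{hyperbolic} free-by-free group can fail to be cubulable; see \cite{MMS} for the related problem with surface kernel. \emph{We do not answer this.} All of our examples contain $\Z^2$. In \S\ref{sec:hyperbolic} we explain what our results leave to be done.

\section{Background}\label{sec:background}

Groups are countable and discrete throughout.

\subsection{Property (T) and the Haagerup property}\label{sec:T}

A unitary representation $\pi$ of $E$ has \define{almost invariant vectors} if there are unit vectors $v_n$ with $\norm{\pi(e)v_n-v_n}\to0$ for each $e\in E$. For a subgroup $N\le E$, the pair $(E,N)$ has \define{relative property (T)} if each such representation has a nonzero $N$--invariant vector. The case $N=E$ is \define{property (T)}.

We use the following standard facts \cite[Chapters 1 and 2]{BHV}. Property (T) passes to finite index subgroups. If $G$ has property (T), if $\xi_n$ are almost invariant vectors in a representation of $G$, and if $P$ is the orthogonal projection onto the $G$--invariant vectors, then
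\begin{equation}\label{eq:T}
\norm{\xi_n-P\xi_n}\longrightarrow0 .
\end{equation}
Moreover, in any unitary representation of any group,
\begin{equation}\label{eq:hull}
P\xi\ \text{ lies in the closed convex hull of the orbit of }\ \xi .
\end{equation}
Indeed, $P\xi$ is the unique vector of least norm in that hull.

If $(E,N)$ has relative property (T), then $N$ has bounded orbits in every isometric action of $E$ on a Hilbert space \cite{Jol}. If $N$ is infinite, it follows that $E$ does not have the Haagerup property.

Our one deep input is the following.

\begin{theorem}[Kaluba--Nowak--Ozawa \cite{KNO}, Kaluba--Kielak--Nowak \cite{KKN}, Nitsche \cite{Nit}]\label{th:KKN}
For $r\ge4$, the group $\Aut(\free)$ has property (T).
\end{theorem}

The three papers treat $r=5$, $r\ge6$ and $r=4$, respectively.

\subsection{The enveloping von Neumann algebra}\label{sec:envelope}

For a group $N$, let $M=C^*(N)^{**}$; see \cite[Chapter III]{Tak}. We regard $N$ as a group of unitaries in $M$. Its linear span is $\sigma$--weakly dense. Unitary representations of $N$ extend uniquely to normal representations of $M$, and automorphisms of $N$ extend uniquely to automorphisms of $M$. States on $C^*(N)$ are identified isometrically with normal states on $M$.

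For a subgroup $A\le N$, define a projection in $M$ by
\[
p_A=\bigwedge_{a\in A}\mathbf{1}_{\{1\}}(a),
\]
where $\mathbf{1}_{\{1\}}(a)$ is the spectral projection of $a$ at $1$. In every normal representation of $M$, the element $p_A$ acts as the orthogonal projection onto the $A$--invariant vectors. Hence
\begin{equation}\label{eq:meet}
p_{\langle A,B\rangle}=p_A\wedge p_B .
\end{equation}
We write $z=p_N$. This projection is fixed by $\Aut(N)$.

A \define{trace} on $M$ is a positive normal functional $\tau$ such that $\tau(ab)=\tau(ba)$ for all $a,b\in M$. For any projections $p,q\in M$, Kaplansky's formula says that $p\vee q-p$ is equivalent to $q-p\wedge q$ \cite[Chapter V, \S1]{Tak}. Therefore every trace satisfies
\begin{equation}\label{eq:subadd}
\tau(p\vee q)\le\tau(p)+\tau(q).
\end{equation}

\subsection{The standard form}

The next theorem collects the parts of Haagerup's theory that we need. It holds for all von Neumann algebras, with no countability assumption.

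\begin{theorem}[Haagerup \cite{Haa}]\label{th:standard}
Every von Neumann algebra $M$ has a faithful normal representation on a Hilbert space $H$ containing a closed convex cone $H_+$ with the following properties.
\begin{enumerate}
\item For each positive normal functional $\varphi$ on $M$, there is a unique $\xi_\varphi\in H_+$ such that $\varphi(a)=\langle a\xi_\varphi,\xi_\varphi\rangle$ for all $a\in M$.
\item For any two such functionals, $\norm{\xi_\varphi-\xi_\psi}^2\le\norm{\varphi-\psi}$.
\item There is a unitary representation $g\mapsto U_g$ of $\Aut(M)$ on $H$ such that $U_gH_+=H_+$ and $U_gaU_g^{-1}=g(a)$ for all $a\in M$.
\end{enumerate}
\end{theorem}

By (3) and the uniqueness in (1), we have $U_g\xi_\varphi=\xi_{\varphi\circ g^{-1}}$. Combining this with (2) gives
\begin{equation}\label{eq:PS}
\norm{U_g\xi_\varphi-\xi_\varphi}^2\le\norm{\varphi\circ g^{-1}-\varphi}.
\end{equation}

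\section{Deformations of the trivial character}\label{sec:criterion}

In this section $N$ is an arbitrary group, and $M$, $z$, $H$ and $U$ are as in \S\ref{sec:background}.

\begin{definition}\label{def:deformation}
Let $G\le\Aut(N)$. A \define{$G$--deformation} of $N$ is a sequence of normal states $\varphi_n$ on $M$ such that
\begin{itemize}
\item[(a)] $\varphi_n(z)=0$ for all $n$,
\item[(b)] $\varphi_n(x)\to1$ for each $x\in N$, and
\item[(c)] $\norm{\varphi_n\circ g^{-1}-\varphi_n}\to0$ for each $g\in G$.
\end{itemize}
\end{definition}

It is convenient to restate these conditions in the standard form.

\begin{lemma}\label{lem:vectors}
Let $(\varphi_n)$ be a $G$--deformation and set $\xi_n=\xi_{\varphi_n}$. Then the $\xi_n$ are unit vectors in $H_+$ with $z\xi_n=0$, and for all $x\in N$ and $g\in G$,
\[
\norm{x\xi_n-\xi_n}\to0\qquad\text{and}\qquad\norm{U_g\xi_n-\xi_n}\to0 .
\]
\end{lemma}

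\begin{proof}
We have $\norm{\xi_n}^2=\varphi_n(1)=1$ and $\norm{z\xi_n}^2=\varphi_n(z)=0$. The first limit follows from (b), since $\norm{x\xi_n-\xi_n}^2=2-2\operatorname{Re}\varphi_n(x)$. The second follows from (c) and \eqref{eq:PS}.
\end{proof}

\begin{theorem}[Criterion]\label{th:criterion}
Let $N$ be a normal subgroup of a countable group $E$, and let $G$ be the image of $E$ in $\Aut(N)$. If $N$ has no $G$--deformation, then $(E,N)$ has relative property (T). The converse holds when $E=N\rtimes Q$.
\end{theorem}

\begin{proof}
Write $\kappa\colon E\to G$ for the conjugation map. Suppose that $(E,N)$ does not have relative property (T). Then some representation $\pi$ of $E$ has almost invariant unit vectors $v_n$ but no nonzero $N$--invariant vector. Let $\rho$ be the normal extension of $\pi|_N$ to $M$, and set
\[
\varphi_n(a)=\langle\rho(a)v_n,v_n\rangle\qquad(a\in M).
\]
Condition (a) holds because $\rho(z)=0$, and (b) holds by almost invariance.

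For (c), fix $e\in E$ and let $g=\kappa(e)$. The identity $\rho(g^{-1}(a))=\pi(e)^{-1}\rho(a)\pi(e)$ holds for $a\in N$. By linearity and normality it holds for all $a\in M$. Thus
\[
\varphi_n(g^{-1}(a))=\langle\rho(a)\pi(e)v_n,\pi(e)v_n\rangle ,
\]
and consequently
\[
\norm{\varphi_n\circ g^{-1}-\varphi_n}\le2\norm{\pi(e)v_n-v_n}\longrightarrow0 .
\]
So $(\varphi_n)$ is a $G$--deformation.

Conversely, suppose that $E=N\rtimes Q$ and that $(\varphi_n)$ is a $G$--deformation. By Theorem~\ref{th:standard}(3), the formula
\[
\sigma(xq)=x\,U_{\kappa(q)}\qquad(x\in N,\ q\in Q)
\]
defines a unitary representation of $E$ on $H$. The subspace $zH$ of $N$--invariant vectors is $E$--invariant because $N$ is normal. Its orthogonal complement $(1-z)H$ is therefore a subrepresentation without nonzero $N$--invariant vectors. By Lemma~\ref{lem:vectors}, this complement contains the almost invariant vectors $\xi_{\varphi_n}$. Hence $(E,N)$ does not have relative property (T).
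\end{proof}

Two consequences are worth noting. For split extensions, relative property (T) depends only on the image of $E$ in $\Aut(N)$. Moreover, if it holds for one split extension, then it holds for every extension with the same image, split or not.

\section{Invariant traces on free groups}\label{sec:traces}

We now take $N=\free$, with basis $x_1,\dots,x_r$ and $r\ge2$. The main result of this section says that a vector of $H$ fixed by a large group of automorphisms is close to being $\free$--invariant as soon as finitely many elements of $\free$ move it only slightly. It does not use property (T).

\begin{proposition}\label{prop:trace}
Let $G$ be a finite index subgroup of $\Aut(\free)$ containing $\Inn(\free)$. There is a finite set $X\subset\free$ such that every $U(G)$--invariant vector $\zeta\in H$ satisfies
\[
\norm{(1-z)\zeta}^2\le18\,\max_{x\in X}\norm{x\zeta-\zeta}^2 .
\]
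\end{proposition}

\begin{proof}
For $j=1,2$, let $A_j=\langle x_i: i\ne j\rangle$. These two free factors generate $\free$. For $w\in A_j$, let $\nu_j(w)$ be the automorphism that fixes $A_j$ pointwise and sends $x_j$ to $x_jw$. Then $\nu_j\colon A_j\to\Aut(\free)$ is a homomorphism, so $A_j'=\nu_j^{-1}(G)$ has finite index in $A_j$. Choose a finite set $T_j\subset A_j$ with $A_j=T_jA_j'$, and let
\[
X=\{x_1,x_2\}\cup T_1\cup T_2 .
\]

Let $\zeta$ be $U(G)$--invariant, and set $\delta=\max_{x\in X}\norm{x\zeta-\zeta}$. For $g\in G$ and $a\in M$ we have
\begin{equation}\label{eq:equiv}
g(a)\zeta=U_gaU_g^{-1}\zeta=U_g(a\zeta).
\end{equation}

We first show that each $A_j$ moves $\zeta$ uniformly little. Let $w\in A_j'$. Applying \eqref{eq:equiv} with $g=\nu_j(w)$ and $a=x_j-1$ gives
\[
\norm{x_jw\zeta-\zeta}=\norm{x_j\zeta-\zeta}\le\delta .
\]
Hence
\[
\norm{w\zeta-\zeta}=\norm{x_jw\zeta-x_j\zeta}\le2\delta .
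\]
Any element of $A_j$ has the form $tw$ with $t\in T_j$ and $w\in A_j'$, and
\[
\norm{tw\zeta-\zeta}\le\norm{w\zeta-\zeta}+\norm{t\zeta-\zeta}\le3\delta .
\]
So the orbit $A_j\zeta$ lies in the closed ball of radius $3\delta$ about $\zeta$. By \eqref{eq:hull},
\begin{equation}\label{eq:factor}
\norm{(1-p_{A_j})\zeta}\le3\delta\qquad(j=1,2).
\end{equation}

Next consider the positive normal functional $\tau(a)=\langle a\zeta,\zeta\rangle$ on $M$. It is $G$--invariant by \eqref{eq:equiv}. Since $G$ contains $\Inn(\free)$, we have $\tau(xax^{-1})=\tau(a)$ for all $x\in\free$ and $a\in M$. Equivalently, $\tau(xa)=\tau(ax)$. For fixed $a$, both sides are linear and $\sigma$--weakly continuous in the other variable, and the span of $\free$ is dense in $M$. Thus $\tau$ is a trace.

Finally, \eqref{eq:meet} gives $1-z=(1-p_{A_1})\vee(1-p_{A_2})$. Using \eqref{eq:subadd} and then \eqref{eq:factor}, we conclude that
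\[
\norm{(1-z)\zeta}^2=\tau(1-z)\le\tau(1-p_{A_1})+\tau(1-p_{A_2})\le18\delta^2 .\qedhere
\]
\end{proof}

\begin{remark}
The last step is where invariance under $\Inn(\free)$ is needed. In an arbitrary representation, the spaces of $A_1$--invariant and $A_2$--invariant vectors can contain nearly equal unit vectors and yet intersect trivially.
\end{remark}

\section{Relative property (T)}\label{sec:main}

We can now combine the two preceding sections.

\begin{theorem}[Relative property (T)]\label{th:main}
Suppose that $r\ge4$ and that the monodromy group of \eqref{ses} has finite index in $\Out(\free)$. Then the pair $(E,\free)$ has relative property (T).
\end{theorem}

\begin{proof}
The image of $E$ in $\Aut(\free)$ is $G=E_\Gamma$. It contains $\Inn(\free)$ and has finite index in $\Aut(\free)$, so it has property (T) by Theorem~\ref{th:KKN}. By Theorem~\ref{th:criterion}, it suffices to show that $\free$ has no $G$--deformation.

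Suppose that there is one, and let $\xi_n\in H$ be the unit vectors of Lemma~\ref{lem:vectors}. They are almost invariant for the representation $U$ of $G$. Let $\zeta_n$ be the orthogonal projection of $\xi_n$ onto the $U(G)$--invariant vectors. Then $\norm{\zeta_n-\xi_n}\to0$ by \eqref{eq:T}. For each $x\in\free$, it follows that
\[
\norm{x\zeta_n-\zeta_n}\le\norm{x\xi_n-\xi_n}+2\norm{\zeta_n-\xi_n}\longrightarrow0 .
\]
The set $X$ of Proposition~\ref{prop:trace} is finite and does not depend on $n$, so $\norm{(1-z)\zeta_n}\to0$. On the other hand, $z\xi_n=0$, and therefore
\[
1=\norm{(1-z)\xi_n}\le\norm{(1-z)\zeta_n}+\norm{\xi_n-\zeta_n}\longrightarrow0 .
\]
This contradiction proves the theorem.
\end{proof}

\begin{corollary}\label{cor:T}
Under the hypotheses of Theorem~\ref{th:main}, the group $E$ has property (T) if and only if $Q$ does. In particular, the holomorph $\free\rtimes\Aut(\free)$ has property (T) for $r\ge4$.
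\end{corollary}

\begin{proof}
Property (T) passes to quotients. Conversely, suppose that $Q$ has property (T), and let $\pi$ be a representation of $E$ with almost invariant vectors. The orthogonal complement of the $\free$--invariant vectors is a subrepresentation. It has no almost invariant vectors, by Theorem~\ref{th:main}. Hence the subrepresentation of $\free$--invariant vectors does have almost invariant vectors. That subrepresentation factors through $Q$, so it contains a nonzero invariant vector. The last assertion follows from Theorem~\ref{th:KKN}.
\end{proof}

\section{Free-by-free groups}\label{sec:fbf}

\subsection{Failure of the Haagerup property}

We now answer Question~\ref{q:haagerup}.

\begin{theorem}[Free-by-free groups]\label{th:fbf}
For each $r\ge4$ there is a semidirect product $E=\free\rtimes F_2$ such that $(E,\free)$ has relative property (T). The group $E$ is residually finite and locally indicable, and it has a finite $2$--dimensional classifying space. It does not have the Haagerup property, and $\free$ has bounded orbits in every action of $E$ on a $\mathrm{CAT}(0)$ cube complex of any dimension.
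\end{theorem}

\begin{proof}
By a theorem of B.~H.~Neumann \cite{Neu}, the group $\Aut(\free)$ is generated by two elements $\phi_1,\phi_2$ when $r\ge4$. Let
\[
E=\big\langle x_1,\dots,x_r,t_1,t_2\ \big|\ t_jx_it_j^{-1}=\phi_j(x_i)\ \text{ for all }i,j\big\rangle=\free\rtimes F_2 .
\]
The monodromy group is $\Out(\free)$, so $(E,\free)$ has relative property (T) by Theorem~\ref{th:main}. As recalled in \S\ref{sec:T}, this rules out the Haagerup property.

The presentation complex is a graph of roses whose attaching maps are homotopy equivalences, so it is aspherical. The group $E$ is residually finite by Mal'cev's theorem on split extensions with finitely generated kernel. A nontrivial finitely generated subgroup of $E$ either lies in $\free$ or has nontrivial image in $F_2$. In both cases it surjects onto $\Z$, so $E$ is locally indicable.

Finally, suppose that $E$ acts on a $\mathrm{CAT}(0)$ cube complex, and fix a vertex $o$. For a vertex $v$, let $\chi_v$ be the indicator function of the set of half-spaces containing $v$. Then $e\mapsto\chi_{eo}-\chi_o$ is a cocycle with values in $\ell^2$ of the set of half-spaces, and its squared norm is twice the combinatorial distance from $o$ to $eo$. This cocycle defines an isometric action of $E$ on a Hilbert space, so it is bounded on $\free$. Hence the orbit $\free\cdot o$ is bounded.
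\end{proof}

Since $E$ is locally indicable, none of its nontrivial subgroups has property (T). The same construction works with $F_2$ replaced by any group that surjects onto $F_2$. For example, there are extensions of $\free$ by closed surface groups in which $\free$ has relative property (T).

\subsection{Injective monodromy}

\begin{theorem}[Injective monodromy]\label{th:faithful}
For each $r\ge6$ there is an undistorted free subgroup $\Gamma\le\Out(\free)$ of rank $2$ such that $E_\Gamma$ does not have the Haagerup property.
\end{theorem}

\begin{proof}
Write $\free=A*B$, where $A$ has rank $r-2\ge4$ and $B$ has rank $2$. Choose a surjection $\alpha\colon F_2\to\Aut(A)$. Choose also an isomorphism $\bar\beta$ from $F_2$ onto a subgroup of $\SL_2(\Z)$ that acts convex cocompactly on the hyperbolic plane. Since a matrix $m\in\SL_2(\Z)$ moves the point $i$ a distance $2\log\norm{m}$, there is $c>0$ such that
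\begin{equation}\label{eq:schottky}
\log\norm{\bar\beta(q)}\ge c|q|-1/c\qquad(q\in F_2).
\end{equation}
The map $\Aut(B)\to\GL_2(\Z)$ is onto and $F_2$ is free, so $\bar\beta$ lifts to a homomorphism $\beta\colon F_2\to\Aut(B)$.

Let $\theta(q)\in\Aut(\free)$ act as $\alpha(q)$ on $A$ and as $\beta(q)$ on $B$, and let $\Gamma$ be the image of $\theta(F_2)$ in $\Out(\free)$. The action of $\theta(q)$ on $H_1(\free)=H_1(A)\oplus H_1(B)$ is block diagonal, with second block $\bar\beta(q)$. Thus $F_2\to\Gamma$ is an isomorphism. The logarithm of the norm of the action on $H_1(\free)$ is bounded by a multiple of word length in $\Out(\free)$, so \eqref{eq:schottky} shows that $\Gamma$ is undistorted.

Now $E_\Gamma\cong\free\rtimes_\theta F_2$ contains $A\rtimes_\alpha F_2$, in which $A$ has relative property (T) by Theorem~\ref{th:main}. Hence $A$ has bounded orbits in every isometric action of $E_\Gamma$ on a Hilbert space, and no such action is proper.
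\end{proof}

\section{The hyperbolic case}\label{sec:hyperbolic}

None of the extensions in Theorem~\ref{th:main} is hyperbolic. Indeed, the group $E_\Gamma$ contains a nonzero power of the automorphism $x_1\mapsto x_1x_2$ that fixes the other basis elements. Any lift of this power to $E$ commutes with $x_2$ and has infinite order in $Q$, so together with $x_2$ it generates $\Z^2$. The groups of Theorem~\ref{th:faithful} contain such extensions and are not hyperbolic either. Our argument relies on these Nielsen automorphisms in Proposition~\ref{prop:trace}, and it also relies on property (T) for $E_\Gamma$. Neither is available when $\Gamma$ is free and purely atoroidal.

Theorem~\ref{th:criterion} does apply in that setting. If $\Gamma\le\Out(\free)$ is free, then $E_\Gamma$ splits over $\free$. So $(E_\Gamma,\free)$ has relative property (T) if and only if $\free$ has no $E_\Gamma$--deformation. This leaves the following question.

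\begin{question}
Is there a finitely generated free subgroup $\Gamma\le\Out(\free)$ that quasi-isometrically embeds into the co-surface graph and for which $\free$ has no $E_\Gamma$--deformation?
\end{question}

For such a subgroup, $E_\Gamma$ would be hyperbolic by \cite{DT1,DT2}. By Theorem~\ref{th:criterion} and the last paragraph of the proof of Theorem~\ref{th:fbf}, it would admit no metrically proper action on a $\mathrm{CAT}(0)$ cube complex.

\end{document}
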